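\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathbf i}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fd}{\mathfrak d}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[The optimal stability time of full dimensional KAM tori]{The Optimal Stability Time of Full Dimensional KAM Tori for the Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
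\subjclass[2020]{Primary 37K55, 37K45; Secondary 35B35, 35Q55}
\keywords{Full dimensional tori; stability time; Lyapunov instability; NLS equation}

\begin{abstract}
We determine the stability time of full dimensional KAM tori with amplitudes $|q_n|\asymp e^{-r|n|^\theta}$, $0<\theta<1$, for the 1D quintic Schr\"odinger equation with a Fourier multiplier. For almost every frequency, solutions starting at distance $\tau$ from the torus stay within distance $2\tau$ up to the time $\exp((\kappa_\theta r-o(1))|\ln\tau|^{1+\theta})$, with $\kappa_\theta$ explicit. The exponent and the constant are optimal: outside a set of couplings of Hausdorff dimension zero, some of these solutions reach distance $1/\tau$ by the time $\exp((\kappa_\theta r+o(1))|\ln\tau|^{1+\theta})$. For an arbitrary Diophantine frequency we obtain the time $\exp(c(|\ln\tau|/\ln|\ln\tau|)^{1+\theta})$, which is optimal in that class up to the value of $c$.
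\end{abstract}

\maketitle

\section{Introduction and main results}

Let $H=H_0(I)+\epsilon H_1(\varphi,I)$ be an analytic Hamiltonian with finitely many degrees of freedom. If $H_0$ is non-degenerate and $\epsilon$ is small, the KAM theorem provides many invariant tori of full dimension. An orbit starting at distance $\tau$ from one of them stays close to it for a time that is exponential in a power of $1/\tau$, and doubly exponential when $H_0$ is convex \cite{MG}. Bounds in the opposite direction usually concern Hamiltonians designed for the purpose; see \cite{Boun,FF}.

For Hamiltonian PDEs, KAM theory began with finite dimensional tori \cite{Kuk,Way}, and the first infinite dimensional ones had extremely fast decaying amplitudes \cite{Bou96,Pos02}. Bourgain \cite{Bou05} constructed full dimensional tori of the 1D nonlinear Schr\"odinger equation (NLS) with amplitudes of order $e^{-r|n|^{1/2}}$. Cong, Liu, Shi and Yuan \cite{CLSY} treated $e^{-r|n|^\theta}$ for all $0<\theta<1$. Their main theorem states that a solution at distance $\tau$ from the torus remains within distance $2\tau$ for
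\begin{equation}\label{old}
|t|\le\tau\exp\big(\tfrac14|\ln\tau|^{1+\theta/10}\big).
\end{equation}
The existence theory has since been extended to general actions \cite{BMP21}, to slower decay \cite{Con}, and to equations without external parameters \cite{BGR,BP}. An obstruction at polynomial decay is given in \cite{TL}. Long time stability has been studied mostly near the origin \cite{FG,BMP20,YL} and near finite dimensional tori \cite{CLY}, and some finite dimensional tori of the 2D cubic NLS are known to be unstable \cite{GHHMP}. For the tori of \cite{Bou05,CLSY} we are aware of no improvement of \eqref{old} and of no upper bound on the stability time. This paper is about the following question.

\vskip8pt
{\it For how long is such a full dimensional torus stable, and what happens afterwards?}
\vskip8pt

We study the same equation as \cite{Bou05,CLSY},
\begin{equation}\label{nls}
\ii u_t-u_{xx}+Mu+\epsilon|u|^4u=0,\qquad x\in\mathbb R/2\pi\Z,
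\end{equation}
where $\epsilon>0$ and $Me^{\ii nx}=V_ne^{\ii nx}$ with $V$ real and bounded. It is globally well posed in $H^1$. The Fourier coefficients of $u$ satisfy $\dot q_n=\ii\,\partial H/\partial\bar q_n$ with
\[
H=\sum_n(n^2+V_n)|q_n|^2+\epsilon P,\qquad
P=\frac13\sum_{n_1-n_2+\dots-n_6=0}q_{n_1}\bar q_{n_2}q_{n_3}\bar q_{n_4}q_{n_5}\bar q_{n_6}.
\]
Fix $0<\theta<1$ and $r>0$, and put $\br n=\max\{1,|n|\}$. The distance to a torus $\fT$ is, as in \cite{CLSY},
\[
d(q,\fT)=\inf_{q'\in\fT}\ \sup_n|q_n-q_n'|e^{r\br n^\theta}.
\]
The \emph{escape time} $T(\tau,\tau')$ is the infimum of the $|t|$ for which some solution satisfies $d(q(0),\fT)\le\tau$ and $d(q(t),\fT)>\tau'$.

All integer vectors in this paper have finite support. Let $\DC_\gamma$ be the set of $\omega\in[-1,1]^\Z$ satisfying Bourgain's Diophantine condition
\[
\mathrm{dist}(\ell\cdot\omega,\Z)\ge\frac{\gamma}{\fd(\ell)}\quad\text{for all }\ell\neq0,\qquad
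\fd(\ell)=\prod_n(1+\ell_n^2\br n^4).
\]

\begin{theorem}\label{T1}
For every $\gamma>0$ there are $\epsilon_0,c,C>0$ with the following property. If $\omega\in\DC_\gamma$ and $0<\epsilon\le\epsilon_0$, there is $V$ with $\|V-\omega\|_\infty\le C\epsilon$ such that \eqref{nls} has a full dimensional invariant torus $\fT=\fT(\omega,\epsilon)$ for which:
\begin{itemize}
\item[(1)] $\frac12e^{-r\br n^\theta}\le|q_n|\le e^{-r\br n^\theta}$ on $\fT$;
\item[(2)] the frequencies are $\Omega_n=n^2+\omega_n$;
\item[(3)] $\fT$ is linearly stable, in the sense that $H$ has a normal form of order two around it;
\item[(4)] for all small $\tau$, independently of $\epsilon$,
\[
T(\tau,2\tau)\ge\exp\Big(c\Big(\frac{|\ln\tau|}{\ln|\ln\tau|}\Big)^{1+\theta}\Big).
\]
\end{itemize}
\end{theorem}

Items (1)--(3) are known \cite{Bou05,CLSY}. We repeat the construction because we need more information from it, and $\fT(\omega,\epsilon)$ always means the torus of Section \ref{sKAM}.

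Fix any $\beta\in(0,1]$ and let $\PP$ be the uniform product measure on $[-\beta,\beta]^\Z$. Since $\sum_\ell\fd(\ell)^{-p}<\infty$ for $p>1/2$, we have $\PP(\DC_\gamma)\to1$ as $\gamma\to0$. Define
\begin{equation}\label{kappa}
\kappa_\theta=\frac{\theta^\theta}{(1+\theta)^{1+\theta}A^\theta},\qquad
A=\int_{\mathbb R}\ln\coth\frac{|x|^\theta}2\,dx=4\,\Gamma\Big(1+\frac1\theta\Big)\sum_{j\ge1\text{ odd}}j^{-1-1/\theta}.
\end{equation}
The main result is the following.

\begin{theorem}\label{T2}
For $\PP$-almost every $\omega\in\DC_\gamma$:
\begin{itemize}
\item[(1)] for every $\epsilon\in(0,\epsilon_0]$, as $\tau\to0$,
\[
T(\tau,2\tau)\ge\exp\big((\kappa_\theta r-o(1))|\ln\tau|^{1+\theta}\big);
\]
\item[(2)] for every $\epsilon\in(0,\epsilon_0]$ outside a set of Hausdorff dimension zero,
\begin{equation}\label{sharp}
\lim_{\tau\to0}\frac{\ln T(\tau,2\tau)}{|\ln\tau|^{1+\theta}}
=\lim_{\tau\to0}\frac{\ln T(\tau,1/\tau)}{|\ln\tau|^{1+\theta}}=\kappa_\theta r.
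\end{equation}
\end{itemize}
\end{theorem}

In particular these linearly stable tori are Lyapunov unstable for the distance $d$. The factor $\ln|\ln\tau|$ in Theorem \ref{T1} cannot be removed either.

\begin{theorem}\label{T3}
If $\gamma$ is small, there is $\omega\in\DC_\gamma\cap[-\beta,\beta]^\Z$ such that, for every $\epsilon\in(0,\epsilon_0]$ outside a set of Hausdorff dimension zero,
\[
\liminf_{\tau\to0}\Big(\frac{\ln|\ln\tau|}{|\ln\tau|}\Big)^{1+\theta}\ln T(\tau,1/\tau)<\infty.
\]
\end{theorem}

\begin{remark}
We do not know whether the exceptional set of couplings is empty. It can be avoided by adjusting the amplitudes. Given $\epsilon$, take a non-exceptional $\epsilon'$ close to it. Then $(\epsilon'/\epsilon)^{1/4}\fT(\omega,\epsilon')$ is invariant for \eqref{nls} with coupling $\epsilon$ and a suitable $V$, has properties (1)--(4), and satisfies \eqref{sharp}. The instability takes place in the Gevrey norm defining $d$; we claim no growth of Sobolev norms.
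\end{remark}

\begin{remark}
Here is the plan. There are $e^{(1+o(1))S}$ relevant harmonics whose size near the torus exceeds $\exp(-\kappa_\theta rS^{1+\theta})$. Their divisors are typically at least $e^{-(1+o(1))S}$, so they can be averaged out at distance $\tau$ as long as $S$ is slightly less than $|\ln\tau|$. Just beyond this threshold we find a resonance that couples two very high modes, and make it exact by dilating the torus. The main difficulty is to bound its coefficient from below. The leading Taylor coefficient in $\epsilon$ is a sum with many cancellations, but its derivative in one well chosen frequency has none (Lemma \ref{positive}).

Working in the variables $q_n,\bar q_n$ with a weight that discounts the largest mode is Bourgain's idea \cite{Bou05}. The majorant norms and the Herman type counterterm scheme are adapted from \cite{BMP20,BMP21}. Running such a scheme at resonant frequencies, with a remainder, is in the spirit of \cite{EFK}. Other resonant exchanges of action in the quintic NLS appear in \cite{GT,TL}.
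\end{remark}

\section{The Norm of the Hamiltonian}

Write $|\ell|=\sum|\ell_n|$, let $e_n$ be the unit vectors, and set
\[
\Lambda=\Big\{\ell:\sum\ell_n=\sum n\ell_n=0\Big\},\qquad
q^\ell=\prod_{\ell_n>0}q_n^{\ell_n}\prod_{\ell_n<0}\bar q_n^{\,-\ell_n}.
\]
A nonzero $\ell\in\Lambda$ has $|\ell|\ge4$. We list the modes of the factors of $q^\ell$, with multiplicity, as $n_1,n_2,\dots$, where $|n_1|\ge|n_2|\ge\cdots$.

Let $\theta_1=(1+\theta)/2$. A \emph{weight} is a sequence $w(n)=f(\br n)$, where $f\in C^1[1,\infty)$ satisfies $0\le xf'(x)\le\theta_1f(x)$ and $f(x)\ge cx^{\theta/2}$ for some $c>0$. Put
\[
w_*(n)=r\br n^\theta,\qquad w_0(n)=\tfrac14(1-\theta)r\br n^{\theta/2}.
\]
Their positive multiples are weights, and so is $tw_*-w_0$ for $t\ge1/2$. Define
\[
|\ell|_w=\sum|\ell_n|w(n),\qquad \cN_w(\ell)=|\ell|_w-2w(n_1),\qquad \cN_w(0)=0 .
\]
The next lemma refines \cite[Lemma 2.1]{CLSY}. For the constant $\kappa_\theta$ it matters that its coefficients tend to one.

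\begin{lemma}\label{weight}
For every weight $w$ and $\ell\in\Lambda$,
\[
\cN_w(\ell)\ge\sum_{i\ge3}\big(1-\theta_1(i-2)^{\theta_1-1}\big)w(n_i)\ge(1-\theta_1)\sum_{i\ge3}w(n_i).
\]
\end{lemma}

\begin{proof}
Let $x_i=\br{n_i}$. The function $f(x)x^{-\theta_1}$ is nonincreasing. Hence $f'(z)\le\theta_1(i-2)^{\theta_1-1}f(x_i)/x_i$ for $i\ge3$ and $z\ge(i-2)x_i$, and so
\[
f(x_2+\dots+x_i)-f(x_2+\dots+x_{i-1})\le\theta_1(i-2)^{\theta_1-1}f(x_i).
\]
Sum over $i\ge3$ and use $x_1\le\sum_{i\ge2}x_i$.
\end{proof}

Let $I_n=\frac34e^{-2w_*(n)}$, $J_n=q_n\bar q_n-I_n$ and $\mathcal T=\{q:|q_n|^2=I_n\text{ for all }n\}$. Hamiltonians are taken modulo constants and expanded as
\[
H=\sum_{\ell\in\Lambda}\ \sum_{m\ge0}H_{\ell m}J^mq^\ell .
\]
We call $\ell$ the \emph{harmonic} of a term and put $\nu_n=|\ell_n|+2m_n$, so that $|\nu|$ is its degree. $H$ is \emph{real} if $H_{-\ell,m}=\overline{H_{\ell m}}$.

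\begin{definition}
For a weight $w\le w_*$, $4\le s\le8$ and $0<\mu\le\frac12$, put $b_n=se^{-w(n)}$ and
\[
\|H\|_{w,s,\mu}=\sup_j\sum_{\ell,m}|H_{\ell m}|\,\nu_j\,\mu^{|m|-1}\,b^\nu b_j^{-2},\qquad b^\nu=\prod_nb_n^{\nu_n}.
\]
We omit $\mu$ when $\mu=\frac12$. With $\|q\|_w=\sup_n|q_n|e^{w(n)}$, and $\bar q$ regarded as independent of $q$, let
\[
\cD_{w,s,\mu}=\Big\{(q,\bar q):\ \|q\|_w,\|\bar q\|_w<s,\ \ \sup_n|J_n|b_n^{-2}<\mu\Big\}.
\]
\end{definition}

For $\mu=\frac12$ this domain contains the ball of radius $2$. Termwise differentiation gives, on $\cD_{w,s,\mu}$,
\begin{equation}\label{field}
|\partial_{q_j}H|,\ |\partial_{\bar q_j}H|\le b_j\|H\|_{w,s,\mu},\qquad |\{J_j,H\}|\le\mu b_j^2\|H\|_{w,s,\mu},
\end{equation}
where $\{H,F\}=\ad_FH=\ii\sum_n(\partial_{q_n}H\,\partial_{\bar q_n}F-\partial_{\bar q_n}H\,\partial_{q_n}F)$.

The norm increases with $s$. Considering the cases $m_j\ge1$ and $\ell_j\ne0$, we see that
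\begin{equation}\label{gain}
|\nu|_w-2w(j)\ge\cN_w(\ell)\ge0\qquad\text{whenever }\nu_j\ge1.
\end{equation}
So adding a weight $w'$ to $w$ multiplies each term of the norm by at most $e^{-\cN_{w'}(\ell)}$. In particular,
\begin{equation}\label{mono}
\|H\|_{w+w',s,\mu}\le e^{-B}\|H\|_{w,s,\mu}\quad\text{if }\cN_{w'}(\ell)\ge B\text{ for all harmonics of }H.
\end{equation}
This always holds with $B=0$, and we use that case without comment.

\begin{lemma}\label{bracket}
Fix $w,\mu$ and let $4\le s'<s\le8$. With absolute constants,
\[
\|\{H,F\}\|_{s'}\le\frac{C}{s-s'}\|H\|_s\|F\|_s,\qquad
\frac1{p!}\|\ad_F^pH\|_{s'}\le\Big(\frac{C\|F\|_s}{s-s'}\Big)^p\|H\|_s .
\]
If $\|F\|_s\le c(s-s')$, the flow $X_F^t$, $|t|\le1$, maps $\cD_{s'}$ into $\cD_s$, and $H\circ X_F^t=e^{t\,\ad_F}H$.
\end{lemma}

\begin{proof}
The expression $\sum|H_{\ell m}|\mu^{|m|}b^\nu$, with constants and all integer vectors $\ell$ allowed, is submultiplicative, because $q_n\bar q_n=I_n+J_n$ and $I_n+\mu b_n^2\le b_n^2$. The $n$th summand of $\{J^mq^\ell,J^{m'}q^{\ell'}\}$ is
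\begin{equation}\label{pb}
J^{m+m'}\{q^\ell,q^{\ell'}\}_n+\ii(m'_n\ell_n-m_n\ell'_n)J^{m+m'-e_n}q^\ell q^{\ell'}.
\end{equation}
For it, that expression is at most $\nu_n\nu_n'\mu^{|m|+|m'|-1}b^{\nu+\nu'}b_n^{-2}$, and each of its terms has multi-index at most $\nu+\nu'-2e_n$. Hence, with $b_n=s'e^{-w(n)}$,
\[
\|\{H,F\}\|_{s'}\le\sup_j\sum|H_{\ell m}||F_{\ell'm'}|\mu^{|m|+|m'|-2}\,\frac{\nu_j+\nu_j'}{b_j^2}\,b^{\nu+\nu'}\sum_n\frac{\nu_n\nu'_n}{b_n^2}.
\]
In the part containing $\nu_j$, sum first over $(\ell',m')$, which gives at most $\|F\|_{s'}$. Then use $|\nu|(s'/s)^{|\nu|-2}\le C/(s-s')$. The other part is symmetric. The second estimate follows by taking $p$ equal steps in $s$ and using $p^p\le e^pp!$. The last assertion follows from \eqref{field} and Taylor's formula in $t$.
\end{proof}

Let $N_x=\sum x_nq_n\bar q_n$ and $[H]=(H_{0,e_n})_n$. In every one of our norms, $\|N_x\|=2\|x\|_\infty$ and $\|[H]\|_\infty\le\|H\|$. We have $w(i+j)\le w(i)+\theta_1w(j)$ for $|j|\le|i|$. Thus $b*b\le Cb$, and submultiplicativity gives $\|P\|_{w,8}<\infty$.

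Put $\Sigma_p=\sum I_n^p$. The mean of $P$ on $\mathcal T$ is $2\Sigma_1^3-3\Sigma_1\Sigma_2+\frac43\Sigma_3$. Therefore $v:=[P]$ satisfies
\begin{equation}\label{v}
v_n=v_{-n}=6\Sigma_1^2-3\Sigma_2-6\Sigma_1I_n+4I_n^2,\qquad v_2>v_1 .
\end{equation}

\begin{remark}
Since $\Omega_n=n^2+O(1)$ is unbounded, solutions of $N_\Omega+H$ are understood coordinatewise. Let $H$ be real with $\|H\|_{w,s,\mu}<\infty$, and let $s'<s$. Duhamel's formula gives a unique solution from each real point of $\cD_{w,s',\mu}$, which continues as long as it stays in this set. Whenever we apply a symplectic map to such a solution, the map and the identity between the Hamiltonians are also defined for a weight $\tilde w\le w-c\br n^\theta$. In $\|\cdot\|_{\tilde w}$ the solution is $C^1$ and the function $N_\Omega$ is holomorphic. So the chain rule applies, and solutions are mapped to solutions.
\end{remark}

\section{The Homological Equations}

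\subsection{Small divisors}
Call $\ell\in\Lambda\setminus\{0\}$ \emph{critical} if $|\sum n^2\ell_n|\le3|\ell|$. For the other nonzero $\ell$ we have $|\ell\cdot\Omega|\ge|\ell|$ whenever $\sup|\Omega_n-n^2|\le2$.

\begin{lemma}\label{div}
Let $w(n)\ge c\br n^\alpha$ be a weight, $\alpha>0$ and $B\ge2$. If $\ell$ is critical and $\cN_w(\ell)\le B$, then $|\ell|+|n_1|\le B^C$. If $\omega\in\DC_\gamma$, then every $\ell\in\Lambda\setminus\{0\}$ with $\cN_w(\ell)\le B$ satisfies
\[
|\ell\cdot\Omega|\ge|\ell|\exp\big(-CB^{1/(1+\alpha)}\ln B\big).
\]
\end{lemma}

\begin{proof}
We may assume that $\ell$ is critical. Let $Q=\sum_{i\ge3}\br{n_i}^2$. Then $|\ell|\le2Q$, and $Q\le B^C$ by Lemma \ref{weight}. If $\ell_{n_1}$ and $\ell_{n_2}$ have the same sign, then $n_1^2\le7Q$. Otherwise $1\le|n_1-n_2|\le Q$ and $|n_1^2-n_2^2|\le7Q$, so $|n_1|\le4Q$. By Lemma \ref{weight} again, $\ell$ has at most $CB^{1/(1+\alpha)}$ nonzero entries. Each contributes a factor at most $B^C$ to $\fd(\ell)$.
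\end{proof}

Put $\theta_2=4/(4+\theta)$. Taking $w=w_0$ and $\alpha=\theta/2$, we find $\Gamma_0=\Gamma_0(\theta,r,\gamma)$ such that
\begin{equation}\label{Gamma}
\Big(\frac{|\ell|}{|\ell\cdot\Omega|}\Big)^p\le\Gamma_0\exp\big(\cN_{w_0}(\ell)^{\theta_2}\big),\qquad p=1,2,3,\quad\omega\in\DC_\gamma .
\end{equation}

\subsection{The solutions}
We treat the inverse divisors as independent parameters. Let $\mathcal M$ be the Banach space of functions $D:\Lambda\setminus\{0\}\to\mathbb C$ with norm
$\|D\|=\sup_\ell|D(\ell)|\exp(-\cN_{w_0}(\ell)^{\theta_2})$, and put
\[
\mathsf DH=-\ii\sum_{\ell\ne0}\sum_mD(\ell)H_{\ell m}J^mq^\ell .
\]
Since $x^{\theta_2}-tx\le t^{-4/\theta}$ for $x\ge0$, \eqref{gain} gives
\begin{equation}\label{D}
\|\mathsf DH\|_{w+tw_0,s}\le\|D\|\exp(t^{-4/\theta})\|H\|_{w,s}.
\end{equation}
If $E$ has no harmonic $0$, then
\begin{equation}\label{defect}
\{N_\Omega,\mathsf DE\}+E=\sum\widetilde D(\ell)E_{\ell m}J^mq^\ell,\qquad\widetilde D(\ell):=1-(\ell\cdot\Omega)D(\ell).
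\end{equation}

Let $\Pi_0,\Pi_1$ be the projections onto the terms with $|m|=0$ and $|m|=1$, and let $\Pi=\Pi_0+\Pi_1$. Suppose that $\Pi R=0$. By \eqref{pb}, $\Pi\{R,F\}=\Pi_1\{R,\Pi_0F\}$. So, given $Y$, the homological equation
\begin{equation}\label{hom}
E=\Pi(Y+\{R,F\}),\qquad F=\mathsf DE,
\end{equation}
is solved by $E=\mathcal L_RY:=\Pi Y+\Pi_1\{R,\mathsf D\Pi_0Y\}$.

\section{Iteration and Convergence}\label{sKAM}

\begin{proposition}\label{KAM}
There are $\epsilon_1,C>0$, depending only on $\theta,r,\gamma$, and holomorphic functions $\lambda,R,E_i,F_i=\mathsf DE_i$ $(i\ge0)$ of $(D,\epsilon)\in\mathcal M\times\mathbb C$, defined for $\|D\|<4\Gamma_0$ and $|\epsilon|<\epsilon_1$, with the following properties.
\begin{itemize}
\item[(a)] $\Pi R=0$, $\|\lambda+\epsilon v\|_\infty\le C|\epsilon|^2$, and in the norm $\|\cdot\|_{w_0/2,7}$
\[
\|R\|\le C|\epsilon|,\qquad\|E_i\|+\|F_i\|\le(C|\epsilon|)^{2^i}.
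\]
\item[(b)] Let $w=w_0$ or $w=tw_*$ with $\frac12\le t\le1$. The symplectic map $\Phi=X^1_{F_0}\circ X^1_{F_1}\circ\cdots$ is holomorphic in $(D,\epsilon)$ and on the $\|\cdot\|_w$-ball of radius $2$, where $\|\Phi-\id\|_w\le C|\epsilon|$.
\item[(c)] Let $\Omega_n=n^2+O(1)$ be such that $\|\widetilde D\|\le1$, and put $Z_i=\{N_\Omega,F_i\}+E_i$. Then
\begin{equation}\label{nf}
(N_{\Omega+\lambda}+\epsilon P)\circ\Phi=N_\Omega+R+G,
\end{equation}
\[
G=\sum_i\Big(\int_0^1Z_i\circ X^t_{F_i}\,dt\Big)\circ X^1_{F_{i+1}}\circ X^1_{F_{i+2}}\circ\cdots,
\]
and $\|G\|_{w,6}\le C\sum_i\|Z_i\|_{w,7}$ for $w$ as in \textup{(b)}.
\item[(d)] The coefficient of $\epsilon^p$ in $R,E_i,F_i,G$ has degree at most $4p+2$.
\end{itemize}
All these objects are real if $\epsilon,\Omega$ are real and $D$ is real and odd.
\end{proposition}

\begin{proof}
Let $\|\cdot\|_i=\|\cdot\|_{t_iw_0,s_i}$, where $t_i=\frac12-\frac1{4(i+1)}$ and $s_i=7+\frac1{i+1}$. Start from $H_0=\epsilon P$ and $\Phi_0=\id$. Suppose that $H_i,\Phi_i$ satisfy
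\begin{equation}\label{ind}
\|H_i\|_i\le1,\qquad\|N_x\circ\Phi_i-N_x\|_i\le c_1\|x\|_\infty\quad(x\in\ell^\infty),
\end{equation}
with a small constant $c_1$. Put $\varepsilon_i=\|\Pi H_i\|_i$, $R_i=H_i-\Pi H_i$ and $\mathcal L_i=\mathcal L_{R_i}$.

\textbf{Step 1. The counterterm.} To bound $[\mathcal L_iY]$ we may use any of our norms. With $\|\cdot\|_{w_0,6}$, Lemma \ref{bracket} and \eqref{D} give $\|[\mathcal L_iY]\|_\infty\le C\|\Pi Y\|_i$, with $C$ independent of $i$. Also $\mathcal L_iN_x=N_x$. If $Cc_1\le\frac12$, a Neumann series yields a unique $\lambda_i\in\ell^\infty$ such that
\[
[\mathcal L_i\widetilde H_i]=0,\qquad\widetilde H_i:=H_i+N_{\lambda_i}\circ\Phi_i .
\]
It satisfies $\|\lambda_i\|_\infty+\|\widetilde H_i-R_i\|_i\le C\varepsilon_i$.

\textbf{Step 2. The new Hamiltonian.} Put $E_i=\mathcal L_i\widetilde H_i$, which has no harmonic $0$, and
\[
F_i=\mathsf DE_i,\qquad\Phi_{i+1}=\Phi_i\circ X^1_{F_i},\qquad H_{i+1}=\widetilde H_i\circ X^1_{F_i}-\int_0^1E_i\circ X^t_{F_i}\,dt .
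\]
By \eqref{hom},
\begin{align*}
H_{i+1}={}&(1-\Pi)(\widetilde H_i+\{R_i,F_i\})+\{\widetilde H_i-R_i,F_i\}\\
&+\sum_{p\ge2}\frac1{p!}\big(\ad_{F_i}^p\widetilde H_i-\ad_{F_i}^{p-1}E_i\big).
\end{align*}
Apply \eqref{D} and Lemma \ref{bracket} a bounded number of times, each time with a loss of order $(i+1)^{-2}$. With $C_i=\exp(C(i+1)^{8/\theta})$, and provided $C_i\varepsilon_i\le1$, we obtain $\varepsilon_{i+1}\le C_i\varepsilon_i^2$ and
\begin{gather*}
\|E_i\|_{i+1}+\|F_i\|_{i+1}+\|H_{i+1}-H_i\|_{i+1}\le C_i\varepsilon_i,\\
\|N_x\circ\Phi_{i+1}-N_x\circ\Phi_i\|_{i+1}\le C_i\varepsilon_i\|x\|_\infty .
\end{gather*}

\textbf{Step 3. Convergence.} Since $\sum2^{-i}\ln C_i<\infty$, we get $C_i\varepsilon_i\le(C|\epsilon|)^{2^i}$, and \eqref{ind} propagates when $\epsilon_1$ is small. Set $R=\lim H_i$ and $\lambda=\sum\lambda_i$. As $\lambda_0=-\epsilon v+O(\epsilon^2)$, (a) holds, and (b) follows from \eqref{field}.

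By construction,
\[
(N_\Omega+\widetilde H_i)\circ X_{F_i}^1=N_\Omega+H_{i+1}+\int_0^1Z_i\circ X^t_{F_i}\,dt .
\]
Induction and passage to the limit give \eqref{nf}. The series for $G$ converges and satisfies the stated bound by Lemma \ref{bracket}, because \eqref{D} and \eqref{defect} give
\begin{equation}\label{Zi}
\|Z_i\|_{w_0,7}\le C\|E_i\|_{w_0/2,7}.
\end{equation}
Holomorphy, reality and the degree bound (d) are preserved by every operation used.
\end{proof}

For $\omega\in\DC_\gamma$ take $D_\omega(\ell)=1/(\ell\cdot\Omega)$, so that $G=0$, and set
\[
V=\omega+\lambda(D_\omega,\epsilon),\qquad\fT(\omega,\epsilon)=\Phi(\mathcal T).
\]
Then $H\circ\Phi=N_\Omega+R$, where $R$ is at least quadratic in $J$. This proves (1)--(3) of Theorem \ref{T1}. We take $\epsilon_0\le\epsilon_1/20$, small in terms of $\theta,r,\gamma$ only. By Cauchy's estimate, $\Phi-\id$ is $C\epsilon_0$-Lipschitz on the ball of radius $3/2$ in each norm of (b). By \eqref{Gamma}, $V$ and $\Phi$ are Lipschitz functions of $\omega\in\DC_\gamma$ for the $\ell^\infty$ distance.

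\section{Long time stability of the tori}

We need a standard averaging lemma (compare \cite{Pos93}). Let $\Pi_\cA$ denote the projection onto the harmonics in a set $\cA$.

\begin{lemma}\label{aver}
Let $\Omega$ be real, $\cA=-\cA\subset\Lambda$, and $|\ell\cdot\Omega|\ge\chi>0$ on $\cA$. Let $H$ be real with $\|H\|_{w,6,\mu}\le h$, and let $p\ge1$ be an integer with $ph\le c\chi$. There is a real map $\Psi=X^1_{F_0}\circ\dots\circ X^1_{F_{p-1}}$ such that $(N_\Omega+H)\circ\Psi=N_\Omega+H'$ and, in the norm $\|\cdot\|_{w,5,\mu}$,
\begin{gather*}
\sum_i\|F_i\|\le2h/\chi,\qquad\|H'\|\le2h,\qquad\|\Pi_\cA H'\|\le e^{-p}h,\\
\|H'-(1-\Pi_\cA)H\|\le Cph^2/\chi .
\end{gather*}
\end{lemma}

\begin{proof}
Let $H_0=H$, and measure $H_i$ with $s=6-i/p$. Put $E_i=\Pi_\cA H_i$ and solve $\{N_\Omega,F_i\}=-E_i$, so that $\|F_i\|\le\|E_i\|/\chi$. The new perturbation is $H_{i+1}=H_i-E_i+Q_i$, where
\[
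Q_i=(e^{\ad_{F_i}}-1)H_i-\int_0^1(e^{t\,\ad_{F_i}}-1)E_i\,dt .
\]
As long as $\|H_i\|\le2h$, Lemma \ref{bracket} gives $\|Q_i\|\le\xi\|E_i\|$ with $\xi=Cph/\chi\le1/e$. Since $E_{i+1}=\Pi_\cA Q_i$, induction yields $\|E_i\|\le\xi^ih$ and $\sum\|Q_i\|\le2\xi h$. Take $H'=H_p$.
\end{proof}

\begin{proposition}\label{stab}
Let $\delta>0$, $\omega\in\DC_\gamma$ and $1\le B\le|\ln\tau|^3$. Suppose that $|\ell\cdot\Omega|\ge\tau^{1-\delta}$ on
$\cA=\{\ell\in\Lambda\setminus\{0\}:\cN_{w_*-w_0}(\ell)\le B\}$.
If $\tau$ is small in terms of $\delta$, then $T(\tau,2\tau)\ge e^B$.
\end{proposition}

\begin{proof}
Since $\Pi R=0$, we have $\|R\|_{w_0,6,\tau}\le2\tau\|R\|_{w_0,6}\le\tau$. Apply Lemma \ref{aver} to $R$ with $w=w_0$, $\mu=h=\tau$, $\chi=\tau^{1-\delta}$ and $p=\lceil B\rceil$. By \eqref{mono}, the part of $H'$ with nonzero harmonics has $\|\cdot\|_{w_*,5,\tau}$-norm at most $3\tau e^{-B}$. The remaining part commutes with every $J_n$.

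Let $\mathsf J(x)=\sup_n|J_n(x)|e^{2w_*(n)}$. At real points near $\mathcal T$ we have $\mathsf J(x)=(\sqrt3+o(1))\,d(x,\mathcal T)$. If $d(q(0),\fT)\le\tau$, then $q(0)=\Phi(x(0))$ with $d(x(0),\mathcal T)\le1.1\tau$, so $\mathsf J(x(0))\le2\tau$. By \eqref{field}, in $\cD_{w_*,4,\tau}$ the maps $\Psi^{\pm1}$ change $\mathsf J$ by $O(\tau^{1+\delta})$, and the flow of $N_\Omega+H'$ changes it by $O(\tau^2e^{-B}|t|)$. So the solution stays in this domain for $|t|\le e^B$, and $q(t)=\Phi(x(t))$ with $\mathsf J(x(t))\le2.1\tau$. This gives $d(x(t),\mathcal T)\le1.3\tau$ and $d(q(t),\fT)\le2\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}\,\textup{(4)}]
Take $\delta=\frac12$ and $B=c(|\ln\tau|/\ln|\ln\tau|)^{1+\theta}$ with $c$ small. The hypothesis of Proposition \ref{stab} follows from Lemma \ref{div} with $\alpha=\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}\,\textup{(1)}]
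Fix a weight with $w(n)/|n|^\theta\to t>0$. For $\ell\neq0$ we have $\PP(|\ell\cdot\Omega|\le x)\le x/\beta$. Combine this with Lemma \ref{div}, Lemma \ref{count}(a) and the Borel--Cantelli lemma over integers $S$. Almost surely, for every $\delta>0$ and all large $S$,
\begin{equation}\label{typical}
|\ell\cdot\Omega|\ge e^{-(1+\delta)S}|\ell|\qquad\text{if }\ell\in\Lambda,\ \ \cN_w(\ell)\le\kappa_\theta tS^{1+\theta}.
\end{equation}
Now use Proposition \ref{stab} with $w=w_*-w_0$, $t=r$ and $S=(1-2\delta)|\ln\tau|$, and let $\delta\to0$.
\end{proof}

\section{The resonant term}

In this section and the next, $0<\delta\le\frac1{100}$ is fixed, $\eta=\theta(1-\theta)/20$, and $S$ is a large integer. We set
\begin{gather*}
B=\kappa_\theta rS^{1+\theta},\qquad\sigma=e^{-(1-\delta)S},\qquad\chi=\exp(-S^{1+\theta/2}),\\
L=\lfloor S^\eta\rfloor,\qquad K=LS,\qquad k=\lfloor S^{1+1/\theta}L^{-3}\rfloor .
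\end{gather*}
Note that $K\ll S^2\ll k$. The symbol $o(\cdot)$ refers to $S\to\infty$. Constants may depend on $\delta$ and $\beta$, except those that restrict $\epsilon_0$. The letter $\ell$ now denotes a selected resonance, and $l$ a general harmonic.

\subsection{A family of resonances}
The factors $q_j,\bar q_j$ with $j\ne0$ are of four types, according to conjugation and the sign of $j$. The vectors $\ell^0$ given by Lemma \ref{count}(b) satisfy $|\ell^0|\le CS$. By the pigeonhole principle we can select a set $\mathcal C$ of $\lceil1/\sigma\rceil$ of them that share the values of $\sum j\ell^0_j$ and $\sum j^2\ell^0_j$ and the number of factors of each type. With $\beta'=\lceil1/\beta\rceil$ put
\[
\ell^{(p)}=\beta'e_{p+2}-(2\beta'-1)e_{p+1}+(\beta'-1)e_p .
\]
Then $\sum\ell^{(p)}_j=0$, $\sum j\ell^{(p)}_j=1$ and $\sum j^2\ell^{(p)}_j=2p+2\beta'+1$. Let $\mathcal F_S$ consist of the vectors $\ell=\hat\ell+e_{n_+}-e_{n_-}$, where $n_+=n_-+k$,
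\[
\hat\ell=\ell^0+(f_1e_1+f_{-1}e_{-1}-f_2e_2-f_{-2}e_{-2})+\ell^{(p)}-e_{j_1}-e_{-j_2},
\]
$\ell^0\in\mathcal C$, $k\le p\le(L+3)k$, and the other integers are chosen as follows.
\begin{itemize}
\item Let $\ell^{\rightarrow}$ and $\ell^{\leftarrow}$ be the restrictions of $\ell$ to $\{j\ell_j>0\}$ and $\{j\ell_j<0\}$. The numbers $f_{\pm1},f_{\pm2}=2K+O(S)$ are such that $q^{\ell^\rightarrow}$ has $2K+1$ factors $q$ and $2K$ factors $\bar q$, while $q^{\ell^\leftarrow}$ has $2K$ factors $q$ and $2K+1$ factors $\bar q$.
\item $j_1=kL^2$, and $j_2=j_1-k+O(S^2)$ is determined by $\sum j\ell_j=0$.
\item We then have $\sum j^2\ell_j=2kn_-+2p-E_*$, where $E_*\sim2j_1^2$ does not depend on $\ell^0,p,n_-$. We let $n_-$ run over the $L$ integers with $2\le E_*/(2k)-n_-<L+2$. Thus $n_\pm\sim LS^{1+1/\theta}$.
\end{itemize}
The summands of $\ell$ have disjoint supports, $\mathcal F_S\subset\Lambda$, and $\#\mathcal F_S\le S^C/\sigma$. Directly from the definitions and \eqref{v},
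\begin{gather}
|\ell|=8K+2,\qquad|\hat\ell|_{w_*}\le(1+o(1))B,\qquad|\ell|_{w_0}\le CS^{1+\theta/2},\label{p1}\\
w_*\Big(k+\sum|j\hat\ell_j|\Big)=o(B),\qquad\ln\fd(\ell)\ge cS\ln S,\label{p2}\\
w_*(n_+)\sim w_*(n_-)\asymp L^\theta B,\qquad w_*(n_+)-w_*(n_-)\ge2S^{1+\theta/2},\label{p3}\\
|\ell\cdot v|=4K(v_2-v_1)+O(S)\ge\tfrac13(v_2-v_1)|\ell| .\label{twist}
\end{gather}

\begin{lemma}\label{exist}
With probability at least $1-C/L$, some $\ell\in\mathcal F_S$ has $|\ell\cdot\Omega|\le\sigma$.
\end{lemma}

\begin{proof}
Let $Y$ be the union of the intervals $\ell^0\cdot\omega+[-\sigma,\sigma]$, $\ell^0\in\mathcal C$, and let $f$ be the sum of their indicator functions. Two of them meet with probability at most $C\sigma$. Hence $\int f\ge2$ and $\mathbb E\int f^2\le C$. By Cauchy--Schwarz, $\mathbb E|Y|^{-1}\le C$.

Condition on all $\omega_j$ with $j\notin[k,(L+3)k+2]$. Then
\[
\ell\cdot\Omega=\ell^0\cdot\omega+c(n_-)+\xi_p,\qquad\xi_p=2p+\ell^{(p)}\cdot\omega,
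\]
where $c(n_-)=2kn_--E_*+O(K)$ is fixed. It suffices that some $\xi_p$ lie in $Y'=\bigcup_{n_-}(-Y-c(n_-))$. These $L$ translates are disjoint and contained in $[3k,(2L+5)k]$. On this interval the densities of the $\xi_p$ add up to at least $\frac14$, because $\beta'\omega_{p+2}$ has density at least $\frac14$ on $[-1,1]$. So $\sum_p\PP(\xi_p\in Y')\ge L|Y|/4$. The $\xi_p$ with $p$ in one residue class modulo $3$ are independent. The conditional probability of failure is therefore at most $e^{-L|Y|/12}\le12/(L|Y|)$. Take expectations.
\end{proof}

\subsection{Making the resonance exact}\label{stune}
Let $w'=\frac12w_*-w_0$ and
\[
\cA_S=\{l\in\Lambda\setminus\{0\}:\cN_{w'}(l)\le0.45B\}.
\]
Let $\mathcal G_S$ be the set of $\omega\in\DC_\gamma\cap[-\beta,\beta]^\Z$ with $|l\cdot\Omega|\ge e^{-0.96S}|l|$ on $\cA_S$. Since $0.9<0.95^{1+\theta}$, \eqref{typical} shows that almost surely, for all large $S$,
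\begin{equation}\label{margin}
|l\cdot\Omega|\ge2e^{-0.96S}|l|\qquad(l\in\cA_S).
\end{equation}
For $\omega\in\mathcal G_S$ and complex $\zeta$ with $\|\zeta\|_\infty<e^{-0.97S}$, define
\[
D_{\omega,\zeta}(l)=\frac1{l\cdot(\Omega+\zeta)}\quad(l\in\cA_S),\qquad D_{\omega,\zeta}(l)=\frac1{l\cdot\Omega}\quad(l\notin\cA_S).
\]
Then $D_{\omega,0}=D_\omega$. By \eqref{Gamma}, $D_{\omega,\zeta}$ is holomorphic in $\zeta$ and $\|D_{\omega,\zeta}\|\le2\Gamma_0$. Moreover $D_{\omega,\zeta}$ and $\partial_\zeta D_{\omega,\zeta}$ are bounded, and Lipschitz in $\omega\in\mathcal G_S$, with constants $C\Gamma_0$.

Apply Proposition \ref{KAM} with $D_{\omega,\zeta}$, the frequency $\Omega+\zeta$ and a coupling $\epsilon'$. The defect $\widetilde D$ vanishes on $\cA_S$ and equals $-l\cdot\zeta/l\cdot\Omega$ elsewhere, so $\|\widetilde D\|\le1$. By \eqref{Zi} and \eqref{mono}, the remainder $G=G(\zeta,\epsilon')$ satisfies
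\begin{equation}\label{G}
\|G\|_{w_0,6}\le C,\qquad\|G\|_{w_*/2,6}\le Ce^{-0.45B}.
\end{equation}
Let $\ell\in\mathcal F_S$. By Proposition \ref{KAM}(d), the coefficient $G_{\ell0}$ vanishes to order $2K$ at $\epsilon'=0$. So \eqref{G}, \eqref{p1} and the maximum principle give
\begin{equation}\label{upper}
|G_{\ell0}(\zeta,\epsilon')|\le|\epsilon'|^{2K}\exp(CS^{1+\theta/2}).
\end{equation}

Write $\Delta=\ell\cdot\Omega$ and $\mathcal O_\ell=\{\omega\in\mathcal G_S:|\Delta|\le\sigma\}$. Let $\omega\in\mathcal O_\ell$, and let $\epsilon,y$ be complex with $|\epsilon|<8\epsilon_0$ and $|y|<2\sigma$. We change the coupling to $\epsilon'=\epsilon+y$ and keep the multiplier $V$, that is, we require
\begin{equation}\label{sameV}
\zeta+\lambda(D_{\omega,\zeta},\epsilon+y)=\lambda(D_\omega,\epsilon).
\end{equation}
By Proposition \ref{KAM}(a), this reads $\zeta=yv+\Theta(\zeta,y)$ with $\Theta(0,0)=0$. By Cauchy's estimates, the differential of $\Theta$ has norm at most $C\epsilon_0$ and is $C$-Lipschitz in $\omega$, with $C=C(\theta,r,\gamma)$. The contraction principle gives a holomorphic solution $\zeta(y)$ with $\zeta(0)=0$ and $\|\zeta'(y)-v\|_\infty\le C\epsilon_0$. By \eqref{twist}, for small $\epsilon_0$,
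\begin{equation}\label{slope}
|\ell\cdot\zeta'(y)-\ell\cdot v|\le\tfrac12|\ell\cdot v|,\qquad|\ell\cdot v|\ge2 .
\end{equation}
Hence there is a unique $y_0=y_0(\epsilon)$ with $\ell\cdot\zeta(y_0)=-\Delta$. It is holomorphic in $\epsilon$ and satisfies $|y_0|\le|\Delta|$. Put
\[
\omega^\epsilon=\omega+\zeta(y_0),\qquad\Omega^\epsilon=\Omega+\zeta(y_0),\qquad\text{so that}\quad\ell\cdot\Omega^\epsilon=0 .
\]
For $|\epsilon|\le4\epsilon_0$, both $y_0$ and $\zeta(y_0)$ are $C\sigma$-Lipschitz in $\epsilon$. In particular $\epsilon+y_0(\epsilon)$ has a unique zero $\epsilon_*$, and $|\epsilon_*|\le\sigma$. By uniqueness $\epsilon_*$ is real, and the other quantities are real for real $\epsilon,y$.

Since $\Theta(0,0)=0$, the function $\Theta$ is $C\sigma$-Lipschitz in $\omega$ at the points considered. This passes to the fixed points. Thus, on each level set of $\Delta$ in $\mathcal O_\ell$, the maps
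\begin{equation}\label{lip}
\omega\mapsto\omega^\epsilon-\omega\quad(0\le\epsilon\le\epsilon_0\text{ fixed}),\qquad\omega\mapsto\omega^{\epsilon_*}-\omega
\end{equation}
are bounded by $C\sigma$ and are $C\sigma$-Lipschitz in $\ell^\infty$. Their coordinates are obtained from those of $\omega$ by countably many algebraic operations and limits, so they are measurable for the product $\sigma$-algebra.

\subsection{The leading coefficient}
Let $\Omega'_j=j^2+\omega'_j$ be real, with $\|\omega'\|_\infty\le2$ and $\ell\cdot\Omega'=0$. A \emph{part} is a vector $\alpha$ such that $q^\alpha$ divides $q^\ell$, $|\alpha|\equiv1\pmod4$, and the \emph{charge} $\varsigma(\alpha)=\sum\alpha_j$ is $\pm1$. Then $\alpha^c=\ell-\alpha$ is a part of the opposite charge. Define
\[
j(\alpha)=\varsigma(\alpha)\sum_jj\alpha_j,\qquad\Delta_\alpha=\Omega'_{j(\alpha)}-\varsigma(\alpha)\,\alpha\cdot\Omega' .
\]
We have $\Delta_\alpha=\Delta_{\alpha^c}$, and $\Delta_\alpha=0$ if $|\alpha|=1$. Call $\alpha$ \emph{inner} if $|\alpha|,|\alpha^c|\ge5$. Set $u_\alpha=1$ when $|\alpha|=1$, and consider the following polynomial in the variables $u_\alpha$ with $\alpha$ inner:
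\[
\mathcal W(u)=\sum_{\varsigma(\alpha)=1}\Delta_\alpha u_\alpha u_{\alpha^c}+\frac13\sum_{\alpha_1+\dots+\alpha_6=\ell}u_{\alpha_1}\cdots u_{\alpha_6}.
\]
Here the $\alpha_i$ are parts of charges $+,-,+,-,+,-$. Its critical points are the solutions of
\begin{equation}\label{rec}
\Delta_\alpha u_\alpha=-\sum_{\alpha_1+\dots+\alpha_5=\alpha}u_{\alpha_1}\cdots u_{\alpha_5}\qquad(\alpha\text{ inner}),
\end{equation}
where the charges alternate, starting with $\varsigma(\alpha)$. Say that $\omega'$ is \emph{regular} if $\Delta_\alpha\ne0$ for all inner $\alpha$. Then \eqref{rec} has a unique solution $u^*$, by induction on $|\alpha|$, and we put $g(\omega')=\mathcal W(u^*)$. This way of summing trees is known in physics as the perturbiner method \cite{RS}.

\begin{lemma}\label{leading}
Let $\omega\in\mathcal G_S$, let $\zeta$ be real with $\|\zeta\|_\infty<e^{-0.97S}$, and suppose that $\omega'=\omega+\zeta$ satisfies $\ell\cdot\Omega'=0$ and is regular. Then the coefficient of $\epsilon'^{\,2K}$ in $G_{\ell0}(\zeta,\epsilon')$ is $g(\omega')$.
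\end{lemma}

\begin{proof}
\textbf{Step 1. Top degree terms.} For a Hamiltonian $H$ as in Proposition \ref{KAM}(d), form a formal series $H^\sharp$ in $q,\bar q$ as follows: in the coefficient of $\epsilon'^{\,p}$ keep the terms of degree $4p+2$, replace $J_j$ by $q_j\bar q_j$, and sum over $p$. This operation respects Poisson brackets and annihilates $N_\lambda$. By conservation of momentum, each coefficient in the formulas below is a finite sum. From \eqref{nf},
\begin{equation}\label{formal}
(N_{\Omega'}+P)\circ\Phi^\sharp=N_{\Omega'}+R^\sharp+G^\sharp,
\end{equation}
where $\Phi^\sharp$ is the formal symplectic map generated by the $F_i^\sharp$. We need the coefficient of $q^\ell$ in $G^\sharp$.

Put $U_j=q_j\circ\Phi^\sharp$ and $\bar U_j=\bar q_j\circ\Phi^\sharp$. The monomials of $U_j$ (respectively $\bar U_j$) that divide $q^\ell$ are the $q^\alpha$ with $\alpha$ a part of charge $+1$ (respectively $-1$) and $j(\alpha)=j$. Call their coefficients $u_\alpha$. Evaluate the identity $\sum dU_j\wedge d\bar U_j=\sum dq_j\wedge d\bar q_j$ on the vector field of $N_{\Omega'}$ and the Euler vector field, and take the coefficient of $q^\ell$. This gives
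\[
0=\sum_{\varsigma(\alpha)=1}\big(|\alpha^c|\,\alpha\cdot\Omega'-|\alpha|\,\alpha^c\cdot\Omega'\big)u_\alpha u_{\alpha^c}
=|\ell|\sum_{\varsigma(\alpha)=1}(\alpha\cdot\Omega')\,u_\alpha u_{\alpha^c}.
\]
So the coefficient of $q^\ell$ on the left of \eqref{formal} is $\mathcal W(u)$. Every monomial of $R^\sharp$, or of a first derivative of $R^\sharp$, contains some $q_j\bar q_j$ and hence does not divide $q^\ell$. The coefficient we need is therefore $\mathcal W(u)$.

\textbf{Step 2. The monomials of $G^\sharp$.} For a monomial with multiplicities $\nu$, consider the minimum of $|\nu|_{w'}-2w'(j)$ over its modes $j$. By \eqref{gain}, it is nonnegative, and it exceeds $0.45B$ for the monomials of $Z_i^\sharp$. Suppose a monomial arises in a bracket of two others, so that $\nu=\nu'+\nu''-2e_n$ with $\nu'_n,\nu''_n\ge1$. If $j$ is one of its modes, say with $\nu'_j\ge1$, then
\[
|\nu|_{w'}-2w'(j)=\big(|\nu'|_{w'}-2w'(j)\big)+\big(|\nu''|_{w'}-2w'(n)\big).
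\]
So the minimum is superadditive under brackets, and it exceeds $0.45B$ for all monomials of $G^\sharp$. In particular, after any two factors of such a monomial are deleted, the others have total $w'$-weight more than $0.45B$.

For a divisor $q^\alpha$ of $q^\ell$, let $\hat\alpha$ be $\alpha$ without its entries at $n_\pm$. Call $\alpha$ \emph{heavy} if $|\hat\alpha|_{w_*}>\frac23B$. We claim that $\alpha$ is heavy whenever $q^\alpha q_j$ or $q^\alpha\bar q_j$ occurs in $G^\sharp$. If $\alpha$ contains at most one of $n_\pm$, delete the factor with mode $j$ and one more, chosen so that no $n_\pm$ is left. If it contains both, delete these two; then $w'(j)=o(B)$ by conservation of momentum and \eqref{p2}. In both cases $\frac12|\hat\alpha|_{w_*}+o(B)>0.45B$, which proves the claim.

\textbf{Step 3. Comparison with $u^*$.} By \eqref{formal},
\[
\{U_j,N_{\Omega'}+R^\sharp+G^\sharp\}=\ii\Omega'_jU_j+\ii(\partial_{\bar q_j}P)(U,\bar U),
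\]
and similarly for $\bar U_j$. If an inner part $\alpha$ is not heavy, then $R^\sharp$ and $G^\sharp$ do not contribute to the coefficient of $q^\alpha$, and we obtain \eqref{rec}. By induction $u_\alpha=u^*_\alpha$ for all such $\alpha$. By \eqref{p1}, each monomial of $\mathcal W$ contains at most one heavy variable, so $\mathcal W$ is jointly affine in the heavy variables. Since $u^*$ is a critical point, $\mathcal W(u)=\mathcal W(u^*)$.
\end{proof}

Let $n_*=\sum j\ell^\rightarrow_j=-\sum j\ell^\leftarrow_j$. Then $n_*\le S^C$, and $n_*>|j|$ for every mode $j$ of $\ell$. The function $g$ depends only on the $\omega'_j$ with $|j|\le n_*$.

\begin{lemma}\label{positive}
Regularity does not depend on $\omega'_{n_*}\in[-2,2]$, and at regular points
\[
\frac{\partial g}{\partial\omega'_{n_*}}\ge(3n_*^2)^{-2K}.
\]
\end{lemma}

\begin{proof}
The only part with charge $+1$ and $j(\alpha)=n_*$ is $\ell^\rightarrow$. So $\omega'_{n_*}$ enters $\mathcal W$ only through $\Delta_{\ell^\rightarrow}$. Since $u^*$ is a critical point,
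\[
\partial g/\partial\omega'_{n_*}=u^*_{\ell^\rightarrow}u^*_{\ell^\leftarrow}.
\]
Let $\alpha$ be a part such that $q^\alpha$ divides $q^{\ell^\rightarrow}$ or $q^{\ell^\leftarrow}$, with $|\alpha|=4p+1\ge5$. All the numbers $j\alpha_j$ have the same sign and $\alpha_0=0$, so
\[
\Delta_\alpha\ge\Big(\sum|j\alpha_j|\Big)^2-\sum j^2|\alpha_j|-2(|\alpha|+1)\ge|\alpha|(|\alpha|-1)-2(|\alpha|+1)>0 .
\]
This proves the first assertion. Also $\Delta_\alpha\le3n_*^2$. The sum in \eqref{rec} is not empty, since we can split off two factors $q$ and two factors $\bar q$. By induction on $p$, all its terms have the sign $(-1)^{p-1}$, and $(-1)^pu^*_\alpha\ge(3n_*^2)^{-p}$. Take $p=K$.
\end{proof}

\subsection{The lower bound}
Let $\cA'=\{l\in\Lambda\setminus\Z\ell:\cN_{w_*}(l)\le LB\}$. Call a set \emph{$S$-thin} if it is a finite union of intervals whose lengths $\rho_i$ satisfy $\sum\rho_i^{1/\ln S}\le S^{-2}$. Given one $S$-thin set for each $S$, the points that lie in infinitely many of them form a set of Hausdorff dimension zero.

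\begin{proposition}\label{lower}
For $\ell\in\mathcal F_S$ there is $\mathcal B_\ell\subset\mathcal O_\ell$, with $\PP(\mathcal B_\ell)\le Ce^{-K}$, such that the following holds. For each $\omega\in\mathcal O_\ell\setminus\mathcal B_\ell$ there is an $S$-thin set $\mathcal E$ such that, for $\epsilon\in[1/S,\epsilon_0]\setminus\mathcal E$,
\[
|G_{\ell0}(\zeta(y_0),\epsilon+y_0)|\ge\exp(-CS^{1+3\theta/4}),\qquad|l\cdot\Omega^\epsilon|\ge2\chi\quad(l\in\cA').
\]
\end{proposition}

\begin{proof}
\textbf{Step 1. A change of variables.} By Lemmas \ref{div} and \ref{count}(a), $\cA'$ contains at most $e^K$ critical vectors, and they are supported in $[-\bar n,\bar n]$ for some $\bar n$ with $n_*\le\bar n\le S^C$. On the hyperplane $\ell\cdot\Omega'=0$ use the $2\bar n$ coordinates $\omega'_j$, $|j|\le\bar n$, $j\ne n_+$. Let $\mathcal X$ be a Borel set in these coordinates that meets every line parallel to one fixed axis in length at most $x$. We claim that
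\begin{equation}\label{meas}
\PP(\omega\in\mathcal O_\ell,\ \omega'\in\mathcal X)\le Cx,
\end{equation}
both for $\omega'=\omega^\epsilon$ with $\epsilon\in[0,\epsilon_0]$ fixed and for $\omega'=\omega^{\epsilon_*}$.

Indeed, use $\Delta$ as a variable in place of $\omega_{n_+}$, and fix $\Delta$ and all $\omega_j$ with $|j|>\bar n$. By \eqref{lip}, in the remaining $2\bar n$ coordinates the map $\omega\mapsto\omega'$ takes values in the cube of half-width $\beta+C\sigma$, and its inverse is $(1+C\sigma)$-Lipschitz in the sup norm. The inverse increases volume by a factor at most $(1+C\sigma)^{2\bar n}$. Since $\bar n\sigma\to0$, Fubini's theorem gives \eqref{meas}.

Let $l\notin\Z\ell$ be supported in $[-\bar n,\bar n]$. On the hyperplane, $l\cdot\Omega'=(l-l_{n_+}\ell)\cdot\Omega'$, and $l-l_{n_+}\ell$ is a nonzero integer vector vanishing at $n_+$. Hence
\begin{equation}\label{meas2}
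\PP(\omega\in\mathcal O_\ell,\ |l\cdot\Omega'|\le x)\le Cx .
\end{equation}

\textbf{Step 2. The other divisors.} Call $\epsilon\in\chi\Z\cap[0,\epsilon_0]$ bad if $|l\cdot\Omega^\epsilon|<3\chi$ for some critical $l\in\cA'$. By \eqref{meas2}, the integral over $\mathcal O_\ell$ of the number of bad points is at most $Ce^K$. Put $\omega$ in $\mathcal B_\ell$ if there are more than $e^{2K}$ of them. Otherwise put their closed $\chi$-neighborhoods in $\mathcal E$. As $\Omega^\epsilon$ is $C\sigma$-Lipschitz in $\epsilon$, the second inequality of the proposition holds outside $\mathcal E$.

\textbf{Step 3. The coefficient.} An inner $\Delta_\alpha$ has the form $l\cdot\Omega'$ with $0<|l|<|\ell|$. So $\omega^{\epsilon_*}$ is almost surely regular, by \eqref{meas2}. Put $\omega$ in $\mathcal B_\ell$ if $\omega^{\epsilon_*}$ is not regular, or if $|g(\omega^{\epsilon_*})|<e^{-K}(3n_*^2)^{-2K}$. By Lemma \ref{positive} and \eqref{meas}, this has probability at most $Ce^{-K}$.

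For $\omega\notin\mathcal B_\ell$ consider the holomorphic function
\[
f(\epsilon)=(\epsilon+y_0)^{-2K}G_{\ell0}(\zeta(y_0),\epsilon+y_0),\qquad|\epsilon|<8\epsilon_0 .
\]
With $Q=CS^{1+\theta/2}$, we have $|f|\le e^Q$ by \eqref{upper}, and $|f(\epsilon_*)|=|g(\omega^{\epsilon_*})|\ge e^{-Q}$ by Lemma \ref{leading}. By Jensen's formula, $f$ has at most $CQ$ zeros in the disc $|\epsilon-\epsilon_*|<4\epsilon_0$. Divide $f$ by their Blaschke product and apply Harnack's inequality. This gives $\ln|f(\epsilon)|\ge-CQS^{\theta/4}$ at every $\epsilon\in[0,\epsilon_0]$ whose distance to the zeros is at least $\exp(-S^{\theta/4})$. Add the remaining points to $\mathcal E$, which is then $S$-thin. Finally, $|\epsilon+y_0|^{2K}\ge(2S)^{-2K}$ for $\epsilon\ge1/S$.
\end{proof}

\section{Instability of the tori}

\begin{proposition}\label{escape}
Let $\ell\in\mathcal F_S$, $\omega\in\mathcal O_\ell\setminus\mathcal B_\ell$ and $\epsilon\in[1/S,\epsilon_0]\setminus\mathcal E$. There are a solution of \eqref{nls} and a time $0<t_*\le e^{(1+\delta)B}$ with
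\[
d(q(0),\fT)\le CS|\ell\cdot\Omega|+e^{-B/20},\qquad|q_{n_+}(t_*)|e^{w_*(n_+)}\ge\exp(S^{1+\theta/2}).
\]
\end{proposition}

\begin{proof}
\textbf{Step 1. Averaging and fine tuning.} Let $y$ be real with $|y-y_0|\le e^{-B/10}$. By \eqref{sameV} and \eqref{nf}, the map $\Phi'=\Phi(D_{\omega,\zeta(y)},\epsilon+y)$ conjugates the Hamiltonian with multiplier $V$ and coupling $\epsilon+y$ to $N_{\Omega+\zeta(y)}+R+G$. By Proposition \ref{lower}, \eqref{upper} and Cauchy's estimate in $y$, we still have $|G_{\ell0}|=e^{o(B)}$, and $|l\cdot(\Omega+\zeta(y))|\ge\chi$ on $\cA'$.

Put $\mu=e^{-B/5}$. By \eqref{G} and $\Pi R=0$,
\[
\|R+G\|_{w_*/2,6,\mu}\le C\mu+Ce^{-0.45B}/\mu\le h:=C'\mu .
\]
Apply Lemma \ref{aver} with the set $\cA'$ and $p=\lceil LB\rceil$. Write $H'=Z+Y$, where $Z$ consists of the harmonics in $\Z\ell$. Since $\cN_{w_*/2}(\ell)\le\frac12|\hat\ell|_{w_*}$, the last estimate of that lemma gives
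\[
|Z_{\ell0}-G_{\ell0}|\le\mu e^{\cN_{w_*/2}(\ell)}\,Cph^2/\chi\le e^{-B/10+o(B)}.
\]
Hence $|Z_{\ell0}|=e^{o(B)}$.

The corrected frequency $\widetilde\Omega=\Omega+\zeta(y)+[Z]$ depends continuously on $y$, and $|\ell\cdot[Z]|\le2h|\ell|=o(e^{-B/10})$. By \eqref{slope} and the intermediate value theorem, we can fix $y$ so that $\ell\cdot\widetilde\Omega=0$.

\textbf{Step 2. The actions.} Let $w=\frac34w_*$, $b_j=5e^{-w(j)}$ and $a=\sqrt{I_{n_-}}$. By \eqref{p3} and \eqref{mono},
\[
e^B=a^{-o(1)},\qquad b_{n_\pm}=a^{3/4+o(1)},\qquad\|Y\|_{w,5,\mu}\le3he^{-LB/4}\le a^7 .
\]
Let $x(t)$ be the solution of $N_{\Omega+\zeta(y)}+Z+Y$ with $x_j(0)=\sqrt{I_j}$. The functions $J_j-\ell_jJ_{n_+}$ commute with all of this Hamiltonian except $Y$. While $0\le t\le e^{2B}$ and $x(t)\in\cD_{w,4,\mu}$, \eqref{field} therefore gives $|J_j-\ell_jJ_{n_+}|\le a^6b_j^2$. For $j=n_-$ this yields $|x_{n_-}|^2+|x_{n_+}|^2\le3a^2$. With $\varrho=a^{1/5}$ we deduce that
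\begin{equation}\label{actions}
|J_j|\le3|\ell_j|a^2+a^6b_j^2\le\varrho^2\mu b_j^2,\qquad|x_{n_\pm}|\le\varrho b_{n_\pm}.
\end{equation}
So the solution stays in the domain, and \eqref{actions} holds, up to the time $e^{2B}$.

\textbf{Step 3. The exchange.} By \eqref{actions}, a term $J^mq^{i\ell}$ of $Z$ is smaller than its majorant by the factor $\varrho^{2|m|+2|i|}$. A derivative in $\bar q_{n_\pm}$ loses one power of $\varrho$, and any other derivative loses at most two. Thus $\dot x_j=\ii\widetilde\Omega_jx_j+O(\varrho^2)$ for $j\ne n_\pm$, and
\[
Z_{\ell0}\,x^{\hat\ell}(t)=\Xi e^{\ii t\hat\ell\cdot\widetilde\Omega}+O(a^{1/3}),\qquad\Xi:=Z_{\ell0}\prod_jI_j^{|\hat\ell_j|/2}.
\]
By \eqref{p1}, $|\Xi|\ge e^{-(1+o(1))B}$. The terms with $|m|+|i|\ge2$ contribute $O(\varrho^3b_{n_\pm})=O(a^{4/3})$ to $\dot x_{n_\pm}$. Since $\ell\cdot\widetilde\Omega=0$, the variables $\xi_\pm=e^{-\ii t\widetilde\Omega_{n_\pm}}x_{n_\pm}$ satisfy
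\[
\dot\xi_-=\ii\,\Xi\,\xi_++O(a^{4/3}),\qquad\dot\xi_+=\ii\,\overline\Xi\,\xi_-+O(a^{4/3}).
\]
At $t_*=\pi/(2|\Xi|)\le e^{(1+\delta)B}$ we therefore have $|x_{n_+}(t_*)|=(1+o(1))a$.

\textbf{Step 4. The original variables.} The function
\[
q(t)=(1+y/\epsilon)^{1/4}\,\Phi'(\Psi(x(t)))
\]
solves \eqref{nls} with multiplier $V$ and coupling $\epsilon$. In the norm $\|\cdot\|_{w_*}$, the map $\Psi$ moves the points of $\mathcal T$ by at most $Ch/\chi$, and $\|\Phi'-\Phi(D_\omega,\epsilon)\|\le C|y|$. Since $\epsilon\ge1/S$ and $|y|\le|\Delta|+e^{-B/10}$, the bound for $d(q(0),\fT)$ follows.

Let $x^\flat\in\mathcal T$ have the same phases as $x=x(t_*)$. Write $x-x^\flat=z+z'$, where $z$ is supported on $\{n_-,n_+\}$ and $z'$ on the complement. By \eqref{p3}, $\sqrt{I_{n_+}}=o(a)$, so
\[
|z_{n_+}|\ge a/2,\qquad\|z\|_w\le2ae^{w(n_+)}.
\]
By \eqref{actions}, $\|z'\|_w\le a^{3/2}$. Here we use $|z'_j|\le|J_j|/\sqrt{I_j}$ on the support of $\hat\ell$, where $w_*(j)\le2B$, and $|z'_j|\le|J_j|^{1/2}$ elsewhere.

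The domain $\cD_{w,4,\mu}$ contains the polydisc around $x^\flat$ with radii $c\sqrt\mu\,b_j$ for $j=n_\pm$ and $c\mu b_j$ for the other $j$. On it $\|\Psi-\id\|_w\le Ch/\chi$. Cauchy's estimate gives
\[
\|\Psi(x)-\Psi(x^\flat)-z\|_w\le\|z'\|_w+\frac{Ch}\chi\Big(\frac{\|z\|_w}{\sqrt\mu}+\frac{\|z'\|_w}\mu\Big)=o(\|z\|_w).
\]
As $\Phi'-\id$ is $C\epsilon_0$-Lipschitz in $\|\cdot\|_w$, the $n_+$th coordinate of $\Phi'\Psi(x)-\Phi'\Psi(x^\flat)$ has modulus at least $a/3$. On the other hand $\|\Phi'\Psi(x^\flat)\|_{w_*}\le2$. So $|q_{n_+}(t_*)|\ge a/4$, and \eqref{p3} finishes the proof.
\end{proof}

From now on $S$ runs over the sequence $S_j=j^{\lceil2/\eta\rceil}$. Along it, $\sum1/L<\infty$ and $S_{j+1}/S_j\to1$.

\begin{proof}[Proof of Theorem \ref{T2}\,\textup{(2)}]
We have $\sum_{\ell\in\mathcal F_S}\PP(\mathcal B_\ell)\le e^{-K/2}$. Combine this with \eqref{margin}, Lemma \ref{exist} and the Borel--Cantelli lemma. For almost every $\omega\in\DC_\gamma$ and all large $S$, there is $\ell\in\mathcal F_S$ with $\omega\in\mathcal O_\ell\setminus\mathcal B_\ell$. Choose one for each $S$. Outside a set of $\epsilon$ of Hausdorff dimension zero, Proposition \ref{escape} then applies for all large $S$.

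Given a small $\tau$, take the first $S$ with $e^{-(1-2\delta)S}\le\tau$, so that $S\sim|\ln\tau|/(1-2\delta)$. The proposition gives $T(\tau,1/\tau)\le e^{(1+\delta)B}$. Hence
\[
\limsup_{\tau\to0}\frac{\ln T(\tau,1/\tau)}{|\ln\tau|^{1+\theta}}\le\frac{(1+\delta)\kappa_\theta r}{(1-2\delta)^{1+\theta}}.
\]
Let $\delta\to0$ along a sequence. Since $T(\tau,2\tau)\le T(\tau,1/\tau)$, part (1) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\delta=\frac1{100}$ and $\gamma_i=(1+2^{-i})\gamma$, with $\gamma$ so small that $\PP(\DC_{2\gamma})>0$. By \eqref{p2}, there is $c_0>0$ such that $\tau_S=\exp(-c_0S\ln S)$ satisfies $\fd(\ell)^{1/10}\ge1/(\sigma\tau_S)$ on $\mathcal F_S$. For $\ell\in\mathcal F_S$ and $|\Delta|=|\ell\cdot\Omega|\le\sigma$, put
\[
\phi_\ell(\omega)=\omega-(1-\tau_S)\Delta\,e_{n_+}.
\]
This map replaces $\Delta$ by $\tau_S\Delta$ and has Jacobian $\tau_S$.

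\textbf{Step 1.} We claim that for each $i$, for almost every $\omega\in\DC_{\gamma_i}$ and all large $S$, there is $\ell\in\mathcal F_S$ with $|\Delta|\le\sigma$ and
\begin{equation}\label{claim}
\phi_\ell(\omega)\in\DC_{\gamma_{i+1}}\cap(\mathcal O_\ell\setminus\mathcal B_\ell).
\end{equation}
Lemma \ref{exist} provides $\ell$ with $|\Delta|\le\sigma$. By \eqref{margin}, $\phi_\ell(\omega)$ satisfies the inequalities on $\cA_S$ that define $\mathcal G_S$. The probability that some $\phi_\ell(\omega)$ leaves $[-\beta,\beta]^\Z$ is at most $S^C\sigma$. The probability that some $\phi_\ell(\omega)$ lies in $\mathcal B_\ell$ is at most $e^{-K/2}/\tau_S$. Both are summable.

Suppose that $\omega\in\DC_{\gamma_i}$ and that $\phi_\ell(\omega)$ violates the condition of $\DC_{\gamma_{i+1}}$ at an integer vector $l$. Then $\gamma_i-\gamma_{i+1}\le\sigma|l_{n_+}|\fd(l)\le\sigma\fd(l)^{3/2}$, so $\fd(l)\ge\sigma^{-1/2}$ for large $S$. Use $\Delta$ as a variable in place of $\omega_{n_+}$. We have
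\[
l\cdot\phi_\ell(\omega)\equiv l_{n_+}\tau_S\Delta+(l-l_{n_+}\ell)\cdot\omega\pmod1 .
\]
The probability that $|\Delta|\le\sigma$ and that the violation occurs is thus at most $C\sigma/\fd(l)$ if $l\notin\Z\ell$, and at most $C/(\tau_S\fd(l))$ if $l\in\Z\ell$. In both cases it is at most $C\sigma\fd(l)^{-9/10}$. The sum over $l$ and $\ell$ is bounded by $S^C\sigma^{1/10}\sum_l\fd(l)^{-7/10}$, which is summable in $S$. The claim follows from the Borel--Cantelli lemma.

\textbf{Step 2.} Preimages of null sets under the countably many maps $\phi_\ell$ are null. So we may pick $\omega^{(0)}\in\DC_{2\gamma}\cap[-\beta,\beta]^\Z$ whose images under all finite compositions of these maps avoid the exceptional sets of Step 1. Define $\omega^{(i+1)}=\phi_\ell(\omega^{(i)})$ by \eqref{claim}, at a scale $S=S^{(i)}$ that we are free to take as large as we wish.

By Proposition \ref{escape}, for the frequency $\omega^{(i+1)}$ and all $\epsilon\in[1/S,\epsilon_0]$ outside an $S$-thin set, there is a solution with
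\[
d(q(0),\fT)\le\tau_S/2,\qquad|q_{n_+}(t_*)|e^{w_*(n_+)}\ge3/\tau_S,\qquad t_*\le e^{2B}.
\]
The multiplier and the torus are Lipschitz in $\omega\in\DC_\gamma$. On $[0,e^{2B}]$, solutions depend continuously in $H^1$ on $V\in\ell^\infty$, uniformly in $\epsilon$ and in bounded data. Hence $T(\tau_S,1/\tau_S)\le e^{2B}$ for the same $\epsilon$ and all $\omega\in\DC_\gamma$ close enough to $\omega^{(i+1)}$ in $\ell^\infty$.

If the scales grow fast enough, the $\omega^{(i)}$ converge to some $\omega\in\DC_\gamma$ for which all these bounds hold. Since $B\le C(|\ln\tau_S|/\ln|\ln\tau_S|)^{1+\theta}$, the theorem follows.
\end{proof}

\section{Appendix}

The constant $\kappa_\theta$ comes from the following count, which is of the type familiar from the theory of partitions.

\begin{lemma}\label{count}
\textup{(a)} Let $w$ be a weight with $w(n)/|n|^\theta\to t>0$. As $S\to\infty$, the number of critical $\ell$ with $\cN_w(\ell)\le\kappa_\theta tS^{1+\theta}$ is at most $e^{(1+o(1))S}$.

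\textup{(b)} For every $\delta>0$ there is $c>0$ such that, for large $S$, at least $e^{(1-\delta/2)S}$ integer vectors $\ell$ are supported in $cS\le|n|\le S/c$, have at least $cS$ nonzero entries, and satisfy $|\ell|_{w_*}\le\kappa_\theta rS^{1+\theta}$.
\end{lemma}

\begin{proof}
Put $n_0=\theta S/((1+\theta)A)$. By \eqref{kappa},
\[
\kappa_\theta S^{1+\theta}=n_0^{1+\theta}A/\theta,\qquad S=(A+A/\theta)n_0 .
\]
Recall that $\sum_{j\in\Z}e^{-|j|y}=\coth(y/2)$.

(a) Given $\delta>0$, choose $i_0>2$ with $(i_0-2)^{\theta_1-1}\le\delta$. By Lemma \ref{div}, there are at most $S^{Ci_0}$ choices for the $i_0$ largest factors of $q^\ell$. By Lemma \ref{weight}, the other factors form a vector $l$ with $|l|_w/(tn_0^\theta)\le An_0/(\theta(1-\delta))$. The number of such $l$ is at most
\[
\exp\Big(\frac{An_0}{\theta(1-\delta)}\Big)\prod_n\coth\frac{w(n)}{2tn_0^\theta}.
\]
By comparison with the integral in \eqref{kappa}, the logarithm of the product is $(A+o(1))n_0$. Let $\delta\to0$.

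(b) Fix a small $c_1>0$. For $c_1n_0\le|n|\le n_0/c_1$ choose the $\ell_n$ independently, giving the value $j$ a probability proportional to $e^{-|j||n/n_0|^\theta}$. Set the other entries to zero. A vector then has probability $e^{-X}/Z$, where
\[
X=\sum|\ell_n||n/n_0|^\theta,\qquad Z=\prod\coth(|n/n_0|^\theta/2).
\]
As $S\to\infty$, $n_0^{-1}\ln Z$ and $n_0^{-1}\mathbb EX$ tend to the integrals over $c_1\le|x|\le1/c_1$ of $\ln\coth(|x|^\theta/2)$ and of $|x|^\theta/\sinh(|x|^\theta)$. The integrals over $\mathbb R$ are $A$ and, by integration by parts, $A/\theta$. So the limits are strictly smaller than $A$ and $A/\theta$, and are close to them when $c_1$ is small.

The number of nonzero entries has mean at least $c'n_0$ for some $c'>0$. Both this number and $X$ have variance $O(n_0)$. Hence, with probability at least $\frac12$, there are at least $c'n_0/2$ nonzero entries and $|X-\mathbb EX|\le n_0^{3/4}$. Each such vector satisfies $|\ell|_{w_*}=rn_0^\theta X\le\kappa_\theta rS^{1+\theta}$. If $c_1$ is small enough, it also has probability at most $\frac12e^{-(1-\delta/2)S}$. This gives the required number of vectors.
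\end{proof}

\end{document}
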